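# The second boundary value problem for $\sigma_k$ equations and curvature flows without uniform convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the second boundary value problem for the $k$-Hessian equation, the $k$-curvature equation and their flows on arbitrary smooth bounded convex domains, for all $1\le k\le n$. Both domains may have flat pieces. The solutions are smooth and uniformly convex up to the boundary, and the flows converge exponentially to translating solutions. On convex domains with no boundary regularity we obtain stationary solutions that are smooth inside and $C^{1,\alpha}$ up to the boundary.

## 1. Introduction

Let $n\ge2$ and $1\le k\le n$, and let $\Omega,\Omega^*\subset\mathbb R^n$ be bounded convex domains. Fix $\omega\in\{0,1,-1\}$, and assume $\overline{\Omega^*}\subset B_1$ if $\omega=-1$. Put
$$g(y)=I+\omega\,yy^T,\qquad w(y)=\sqrt{1+\omega|y|^2},$$
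and let $\kappa[u]$ be the eigenvalues of $w(Du)^{-1}g(Du)^{-1}D^2u$. For $\omega=0$ these are the Hessian eigenvalues. For $\omega=1$ and $\omega=-1$ they are the principal curvatures of the graph in Euclidean and Minkowski space. The second boundary condition $Du(\Omega)=\Omega^*$ prescribes the Gauss image.

**Previous results.** For the Monge–Ampère equation, Caffarelli [C1] proved global $C^{1,\alpha}$ regularity on arbitrary convex domains. Global $C^{2,\alpha}$ regularity on uniformly convex domains is due to Delanoë [De], Caffarelli [C2] and Urbas [U1]. Chen, Liu and Wang [CLW] showed that uniform convexity is unnecessary: convex $C^{1,1}$ domains suffice. Collins and Tong [CT] lowered this to $C^{1,\alpha}$. These two proofs rely on affine invariance.

Urbas [U2, U3] treated classes of Hessian and Weingarten equations. Schnürer and Smoczyk [S, SS] and Kitagawa [K] treated flows, and Huang [H] treated mean curvature flow in Minkowski space. Huang, Qu, Wang and Wo solved the $k$-curvature equation [HQWW1] and the flow by $\sigma_k^{1/k}$ [HQWW2]. All these works require both domains to be uniformly convex. To my knowledge, this hypothesis had not been removed for any $k<n$, nor for the flows even when $k=n$.

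**New results.** For smooth domains, call $u$ *admissible* if $u\in C^\infty(\overline\Omega)$, $D^2u>0$ on $\overline\Omega$, and $Du(\Omega)=\Omega^*$. Consider
$$u_t=\Phi\big(x,Du,\sigma_k^{1/k}(\kappa[u])\big),\qquad Du(\cdot,t)(\Omega)=\Omega^*,\tag{1}$$
where $\Phi(x,y,s)$ is smooth on $\overline\Omega\times\overline{\Omega^*}\times(0,\infty)$ and satisfies:

* **(H1)** $\Phi_s>0$, $\Phi_{ss}\le0$, and the range of $\Phi(x,y,\cdot)$ is independent of $(x,y)$.
* **(H2)** If $k<n$, then $\Phi$ is independent of $x$ and $s\mapsto\Phi(y,1/s)$ is convex.

Examples are $fs^\alpha$, $-fs^{-\alpha}$ and $\log(fs)$, with $f=f(y)>0$ and $0<\alpha\le1$. The flow of [HQWW2] is the case $\omega=1$, $\Phi=ws$.

**Theorem A.** *Let $\Omega,\Omega^*$ be bounded convex domains with $C^\infty$ boundaries. For every admissible initial function, (1) has a unique solution for all $t\geq 0$ that is admissible at each time. There are an admissible $u_\infty$ and $a\in\mathbb R$ such that $u(\cdot,t)-at\to u_\infty$ exponentially in every $C^m(\overline\Omega)$. Up to an additive constant, $u_\infty+at$ is the only admissible translating solution.*

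In the next two theorems, $\psi$ is smooth and positive near $\overline{\Omega^*}$.

**Theorem B.** *For the same domains, there are a unique $b>0$ and an admissible $u$, unique up to a constant, with*
$$\sigma_k(\kappa[u])=b\,\psi(Du).\tag{2}$$

**Theorem C.** *Let $\Omega,\Omega^*$ be arbitrary bounded convex domains. For some $b,\alpha>0$, equation (2) has a solution $u\in C^\infty(\Omega)\cap C^{1,\alpha}(\overline\Omega)$ such that $D^2u>0$ in $\Omega$ and $Du:\Omega\to\Omega^*$ is a diffeomorphism.*

Thus, for smooth right-hand sides of the form (2), the theorems of Chen–Liu–Wang and Caffarelli extend to every $k$. For $k=n$, Theorems B and C are known, with rougher data. Theorem A is new also for $k=n$, where it includes parabolic optimal transport with quadratic cost.

Some restriction on the dependence on $x$ is necessary. For two unit balls, an admissible solution of $\Delta u=be^{-\Lambda|x|^2}$ would be radial, by the uniqueness argument in §7. For large $\Lambda$ it would then have $u_{rr}<0$ on the boundary.

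**Method.** As in [C2, CLW], a tangential estimate precedes obliqueness. We replace their affine blow-up by maximum principles, the main new ones being in Lemma 2 and Proposition 4. These use Pogorelov's weight $u_e^2$ and the function $(x-x_0)\cdot(Du-Du(x_0))$, which is also central in [CT]. Our use of $k$ thin directions of a sublevel set is in the spirit of [M]. Section 6 adapts the constant rank method [BG, BIS] to the boundary.

## 2. Preliminaries

Until the proof of Theorem C, both domains are smooth. Let $\rho,\rho^*$ be smooth functions, positive in $\Omega,\Omega^*$ respectively, that equal the signed distance near the boundary. They are concave there, and we may take $|D\rho|\le1$. Let $\nu,\nu^*$ be the inner unit normals.

We use two standard facts about $u_t=G(x,Du,D^2u)$ with the oblique condition $\rho^*(Du)=0$; see [Do], [L, Ch. XIV] and [SS].

* **(P1)** Smooth initial data that satisfy the boundary condition, and at which the problem is parabolic and oblique, give a unique short-time $C^{2+\alpha,1+\alpha/2}$ solution. It is smooth for $t>0$.
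* **(P2)** Suppose $u_t,Du,D^2u$ are bounded and the obliqueness is uniform. Suppose $G$ is smooth, and is concave and uniformly elliptic near a compact convex set of matrices containing the values of $D^2u$. Then all derivatives of $u$ of positive order are bounded away from $t=0$.

We also use the strong maximum principle and Hopf's lemma. Their usual barrier proofs apply to nonnegative viscosity supersolutions.

In §§2–6, $u$ is a smooth solution of (1) on $\overline\Omega\times[0,T)$, admissible at each time, with $T\le\infty$. Fix $\tau\in(0,T)$. Positive constants $c,C$ may depend on the data and on $u|_{[0,\tau]}$, but not on time. The symbol $\asymp$ means comparable up to such constants. Write
$$y=Du,\qquad A=D^2u,\qquad A(\xi,\eta)=\xi\cdot A\eta,$$
and let $|A|$ be the operator norm. Absorbing $w$ into $\Phi$ preserves (H1) and (H2), and the equation becomes
$$u_t=G(x,y,A)=\Phi(x,y,S),\qquad S=\sigma_k^{1/k}(g(y)^{-1}A).$$
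The function $G$ is concave in $A$.

**Boundary identities.** Put $H=\rho^*(Du)$, and on $\partial\Omega$ put $\beta=\nu^*(Du)$ and $\chi=\nu\cdot\beta$. Since $H\ge0$ vanishes on $\partial\Omega$, we have $DH=A\beta=\mu\nu$ with $\mu>0$. Hence $\chi>0$, so $\beta$ points into $\Omega$, and
$$\partial_\beta x=\beta,\qquad \partial_\beta y=\mu\nu,\qquad \partial_\beta u_t=0.\tag{3}$$
Differentiating $H=0$ twice in a tangential direction $\xi$ gives
$$u_{\xi\xi\beta}=\mu D^2\rho(\xi,\xi)-D^2\rho^*(A\xi,A\xi).\tag{4}$$

**The linearized operator.** Let
$$F=G_A,\qquad L=F^{ij}\partial_{ij}+G_y\cdot D-\partial_t,\qquad |\xi|_F^2=F(\xi,\xi).$$
Since $Lu_t=0$ and $\partial_\beta u_t=0$, the function $u_t$ stays between its initial extremes. By (H1), $S\asymp1$.

In an orthonormal eigenbasis of $A$,
$$\sigma_k(g^{-1}A)=\sum_{|J|=k}\det\big((g^{-1})_{JJ}\big)\prod_{j\in J}A_{jj}.$$
Therefore $\sigma_k(A)\asymp1$, and for such $A$ the derivatives $G_x,G_y$ are bounded on all of $\overline\Omega\times\overline{\Omega^*}$. In particular $Lx=G_y$ and $Ly=-G_x$ are bounded.

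Choose a $g$-orthonormal basis $e_i$ that diagonalizes $A$, with eigenvalues $\lambda_1\ge\dots\ge\lambda_n>0$. Then $\lambda_1\cdots\lambda_k\asymp1$, and
$$F=\sum_i f_i\,e_ie_i^T,\qquad f_i\asymp\sigma_{k-1}(\lambda|i)\asymp\frac1{\max(\lambda_i,\lambda_k)},$$
where $\lambda|i$ omits the $i$th entry. It follows that
$$F\ge c(I+A)^{-1},\qquad |FA|\le C,\qquad \operatorname{tr}(AFA)\asymp|A|\ge c,\tag{5}$$
and the first of these inequalities gives
$$|Ae|_F^2\ge c\,\big(A(e,e)-|e|^2\big).\tag{6}$$
Every $k$-dimensional subspace meets $\operatorname{span}(e_k,\dots,e_n)$ nontrivially. Hence
$$\operatorname{tr}(F\Pi)\ge c\operatorname{tr}F\quad\text{for every orthogonal projection $\Pi$ of rank $k$.}\tag{7}$$
Set $\mathcal T=\operatorname{tr}F+|A|$. For smooth $\phi(x,y)$ we have $|L\phi(x,Du)|\le C_\phi\mathcal T$.

**Base points.** Given a base point $(x_0,t_0)$, translate $x,y,t$ so that $x_0$, $Du(x_0,t_0)$ and $t_0$ become $0$. We then consider only $t\le0$. Let $\bar u$ be $u$ minus its spatial tangent plane at the base point. With $C_0=1+\sup|u_t|$, define
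$$U=\bar u+C_0|t|,\qquad U^*=x\cdot y-\bar u+C_0|t|,\qquad Z=U+U^*=x\cdot y+2C_0|t|.$$
Put $U_0=\bar u(\cdot,0)\geq 0$. By convexity of $u$,
$$U_0+|t|\le U\le U_0+2C_0|t|,\qquad U^*\ge|t|+\max_{z\in\overline\Omega}\big(z\cdot y-U_0(z)\big)\ge|t|.\tag{8}$$
Also $DU=y$ and $DU^*=Ax$. By (3), (5) and the convexity of both domains,
$$|LU|+|LU^*|+|LZ|\le C,\qquad \partial_\beta Z=\beta\cdot y+\mu\,\nu\cdot x\le0.\tag{9}$$

## 3. Estimates that use only convexity

The constants in this section do not depend on the smoothness of the boundaries.

**Lemma 1.** *There is $p\ge3$ such that, at each time,*
$$|Du(x)-Du(x')|^p\le C\,(x-x')\cdot(Du(x)-Du(x')).\tag{10}$$
*Consequently, for every base point,*
$$U_0(x)\le C|x|^{p/(p-1)},\qquad |y|^p\le CU^*\le CZ.\tag{11}$$

*Proof.* At times up to $\tau$, (10) follows from $|A|\le C$. Take a base point with $t_0\ge\tau$. Let $e$ be the position, relative to $x_0$, of a point in a fixed ball $B\Subset\Omega$. We claim that
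$$V=Z-\epsilon(e\cdot y)_+^p\ge0\quad\text{on }\overline\Omega\times[-\tau,0]$$
if $p\ge C_0$ is large and then $\epsilon$ is small.

Suppose $V$ has a negative minimum. For small $\epsilon$ it occurs at $t>-\tau$, and there $\sigma:=\epsilon p(e\cdot y)^{p-1}\in(0,1]$. Thus $\sigma e\in\Omega$. At a boundary point we would have
$$\partial_\beta V=\beta\cdot y+\mu\,\nu\cdot(x-\sigma e)<0,$$
which is impossible. So the minimum is interior, and $y=A(\sigma e-x)$.

Since $-x\cdot y\le C_0Z<C_0\sigma(e\cdot y)/p$, we get $A^{-1}(y,y)\le2\sigma\,e\cdot y$. By Cauchy–Schwarz, $A(e,e)\ge e\cdot y/(2\sigma)$. Now (6) gives
$$0\le LV\le C-\frac{(p-1)\sigma}{e\cdot y}|Ae|_F^2\le C-c(p-1)+C\epsilon p^2(e\cdot y)^{p-2}<0.$$
This proves the claim.

Return to the original coordinates, and apply the claim at equal times with each of two points $x,x'$ as base point. With $y'=Du(x')$ and $Z=(x-x')\cdot(y-y')\geq0$, for all $z,z'\in B$ we get
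$$(z-x')\cdot(y-y')\le CZ^{1/p},\qquad (z'-x)\cdot(y'-y)\le CZ^{1/p}.$$
Adding gives $(z-z')\cdot(y-y')\le CZ^{1/p}$, which is (10). Integrating (10) along segments in $\overline\Omega$ and in $\overline{\Omega^*}$, and using (8), gives (11). ∎

In the next two lemmas the base point has $t_0\ge\tau$, and $B_r(r\nu_0)\subset\Omega$ for some unit vector $\nu_0$ and some $r\le1$. Constants may depend on $r$. For a unit vector $e\perp\nu_0$ and $0<\ell\le r$, put
$$z_\pm(\ell)=\pm\ell e+\ell^2\nu_0/r\in\overline\Omega .$$

**Lemma 2 (tangential estimate).** *Let $1<\gamma<2$ and $\theta=1-1/\gamma<\frac12$. Then*
$$U_0(z_\pm(\ell))\le C_\gamma\ell^\gamma,\qquad |e\cdot y|\le C_\gamma(U^*)^\theta .$$

*Proof.* Let $N$ be the maximum of $U_0(z_\pm(\ell))/\ell^\gamma$ over both signs and $0<\ell\le r$. It is attained because $u$ is smooth. After possibly replacing $e$ by $-e$, it is attained at $z_+(s)$. Put $h=Ns^\gamma\le Cs$.

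Suppose $N$ is large. Then $s$, $h$ and $s^2/h$ are small. By (8), $\ell|e\cdot y|\le2N\ell^\gamma+U^*$ for all $\ell\le r$. Taking $\ell=(U^*/N)^{1/\gamma}$ gives
$$s|e\cdot y|\le3h\,(U^*/h)^\theta.\tag{12}$$
The same argument shows that the first assertion of the lemma implies the second. So it suffices to bound $N$.

We reach a contradiction by choosing $K$ large, then $\epsilon$ small, and then letting $N$ be large. Fix $\ell=s/\epsilon$ and $z_\pm=z_\pm(\ell)$, and let $z=\ell^2\nu_0/r$ be their midpoint. Put
$$x'=(1-\epsilon)x+\epsilon z_+,\qquad y'=DU(x',t),\qquad d=x'-x.$$
With $\Lambda=2C_0+2$, define on $\overline\Omega\times[-\tau,0]$
$$W=U(x',t)-(1-\epsilon)U(x,t)+\epsilon(z_-\cdot y-U^*),\qquad \Psi=W-\Lambda\epsilon U^*+\frac{K\epsilon s^2}{h}(e\cdot y)^2 .$$

*Step 1: location of the maximum.* Convexity and (8) give
$$W-2C_0\epsilon|t|\le2\epsilon N\ell^\gamma=2\epsilon^{1-\gamma}h.$$
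Using instead $U(x',t)-U(x,t)\le d\cdot y'$ gives
$$W-2C_0\epsilon|t|\le d\cdot(y'-y)+2\epsilon z\cdot y-2\epsilon U^*.$$
Note that $|\epsilon z|=s^2/(\epsilon r)=o(h)$ as $N\to\infty$. At the base point, $\Psi=U_0(se+\epsilon z)\ge h/2$.

By (12) and $2\theta<1$, the last term of $\Psi$ is at most $\epsilon U^*+C_K\epsilon h$. At a maximum point of $\Psi$ we therefore have $W-2C_0\epsilon|t|\ge h/4+\epsilon U^*$. The two upper bounds for $W$ now yield
$$U^*\le2\epsilon^{-\gamma}h,\qquad d\cdot(y'-y)\ge h/5.\tag{13}$$
In particular $t>-\tau$. By (12) and (13), the number $b=2K\epsilon s^2(e\cdot y)/h$ satisfies
$$|b|\le12K\epsilon^{2-\gamma}s\le s/4.$$
Hence $\hat z=z_-+be/\epsilon$ lies in $B_r(r\nu_0)\subset\Omega$, once $\ell\le r/2$.

*Step 2: the maximum is interior.* We have $D\Psi=v+A\zeta$, where
$$v=(1-\epsilon)(y'-y),\qquad \zeta=\epsilon(\hat z-x)-\Lambda\epsilon x.$$
On the boundary, $\beta\cdot v\ge0$ by convexity of $\Omega^*$, and $\nu\cdot\zeta>0$ by convexity of $\Omega$. Thus $\partial_\beta\Psi>0$, which is impossible. So the maximum is interior and $v=-A\zeta$.

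*Step 3: $A(e,e)$ is large.* Since $\epsilon x=se+\epsilon z-d$,
$$-\zeta=me+\Lambda\epsilon z-(1+\Lambda)d,\qquad m=(2+\Lambda)s-b\asymp s.$$
Take the inner product with $v$. By (13), $d\cdot v\ge h/10\ge\epsilon z\cdot v$, so
$$A^{-1}(v,v)+d\cdot v\le m\,e\cdot v.$$
This gives $e\cdot v\ge ch/s$, and then, by Cauchy–Schwarz,
$$A(e,e)\ge e\cdot v/m\ge ch/s^2.\tag{14}$$
It also gives $d\cdot v\le Cs$. By (10), $|y'-y|\le\epsilon$ for large $N$.

*Step 4: the equation.* Let $A'=D^2u(x',t)$. Since $|d|+|y'-y|\le C\epsilon$, concavity of $G$ gives
$$\operatorname{tr}(FA')\ge\operatorname{tr}(FA)+u_t(x',t)-u_t(x,t)-C\epsilon .$$
The right side is bounded. Multiplying by $(1-\epsilon)^2$, we obtain $L[U(x',t)]\ge LU-C\epsilon$. Thus $L(W-\Lambda\epsilon U^*)\ge-C\epsilon$, with $C$ independent of $K$ and $\epsilon$. By (6) and (14),
$$0\ge L\Psi\ge(cK-C)\epsilon-o(1)\qquad(N\to\infty).$$
This is a contradiction for large $K$. ∎

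**Lemma 3 ($k$ thin directions).** *Let $k\ge2$ and $0<h\le1$. There is an orthogonal projection $\Pi$ of rank $k$ such that $Q=|\Pi x|^2+|y|^2$ satisfies*
$$Q\le Ch^{1/p}\ \text{ on }\{Z\le h\},\qquad LQ\ge c\mathcal T-C.\tag{15}$$

*Proof.* Let $\mathcal E$ be the John ellipsoid of $\Sigma=\{x\in\overline\Omega:U_0\le h\}$, with semiaxes $a_1\le\dots\le a_n$. So $\mathcal E\subset\Sigma$, and $\Sigma$ lies in the $n$-fold dilate of $\mathcal E$.

Let $q$ be the quadratic with minimum $0$ at the centre of $\mathcal E$ and value $2h$ on $\partial\mathcal E$. Then $U_0-q$ has an interior maximum in $\mathcal E$, where $A\le D^2q$. Since $\sigma_k(A)\ge c$,
$$a_1\cdots a_k\le Ch^{k/2}.$$

By (11), $\Sigma$ contains a ball of radius $ch^{1-1/p}$, so $a_1\ge ch^{1-1/p}$. The span of the first two axes contains a unit vector $e\perp\nu_0$. By Lemma 2, the width of $\Sigma$ in that direction is at least $ch^{1/\gamma}$, so $a_2\ge ch^{1/\gamma}$. For $\gamma$ close to $2$ we conclude that
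$$a_k\le Ch^{1/p-(k-2)(1/\gamma-1/2)}\le Ch^{1/(2p)}.$$

Let $\Pi$ project onto the first $k$ axes. If $Z\le h$, then both $0$ and $x$ lie in $\Sigma$, so $|\Pi x|\le2na_k$. Together with (11), this bounds $Q$. The bound for $LQ$ follows from (5) and (7). ∎

Every point of the smooth domain $\overline\Omega$ lies on the boundary of an interior ball of a fixed radius. So Lemmas 2 and 3 hold uniformly for all base points with $t_0\geq\tau$.

## 4. Uniform obliqueness

**Proposition 4.** *There is $\chi_0>0$ with $\chi\ge\chi_0$ on $\partial\Omega\times[0,T)$.*

*Proof.* Suppose $\chi(x_j,t_j)\to0$. Then $t_j\ge\tau$ for large $j$.

*Step 1: a limit point.* By (11), the maps $Du(x,t_j+t)$ are equicontinuous on $\overline\Omega\times[-\tau,0]$. Pass to a subsequence along which they converge uniformly to a map $\mathbf y$, and $x_j\to\bar x$. Let $\mathcal G_j$ and $\mathcal G$ be the corresponding graphs in $(x,y,t)$-space, and let $y_0=\mathbf y(\bar x,0)$.

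The normals $\nu(\bar x)$ and $\nu^*(y_0)$ are orthogonal. Rotate so that they are $e_n$ and $e_1$, respectively. On the compact set
$$\mathcal K=\{x\in\overline\Omega:\ e_n\cdot(x-\bar x)=0,\ \mathbf y(x,0)=y_0\}$$
choose a point maximizing $e_1\cdot x$. Translate this point and $y_0$ to the origin. Then $\nu(0)=e_n$, $x_n\ge0$ on $\overline\Omega$, and $x_1\le0$ on $\mathcal K$.

Put $Z=x\cdot y+2C_0|t|$ and $y'=(y_1,\dots,y_{n-1})$. The inequalities for $LZ$ and $\partial_\beta Z$ in (9) hold on each $\mathcal G_j$. Passing to the limit in (8), (11) and Lemma 2 gives, on $\mathcal G$,
$$|t|\le Z,\qquad |y|^p\le CZ,\qquad |y'|\le C_\theta Z^\theta\quad(0<\theta<\tfrac12).\tag{16}$$

*Step 2: the shape of $\partial\Omega^*$.* There is a vector $e$ with $e\cdot e_n=1$ such that
$$\nu^*(y)\cdot e_n\le C\big(|y'|^2+(e\cdot y)_-\big)\quad\text{for $y\in\partial\Omega^*$ near }0,\tag{17}$$
where $s_-=\max(-s,0)$. To see this, write $\partial\Omega^*$ as $y_1=f(y_2,\dots,y_n)$, with $f$ convex and $Df(0)=0$.

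If $f_{nn}(0)>0$, define $e$ by $e\cdot y=\sum_{i\ge2}f_{ni}(0)y_i/f_{nn}(0)$. Otherwise all $f_{ni}(0)$ vanish by convexity, and we take $e=e_n$. In both cases $|f_n|\le C|y'|^2$ where $e\cdot y=0$. Since $f_n$ is Lipschitz and nondecreasing in $y_n$, (17) follows.

*Step 3: the test function.* Let $q=1-\frac1{4p}$. We choose $\epsilon$ small and then $\eta\in(0,\epsilon)$ small; constants below are independent of both. Define
$$X=\frac{x_n}{\epsilon}+\eta,\qquad Y=(e\cdot y+2\eta)\exp(x_1),$$
$$V=X-X^{3/2}-Y-Y_+^{3/2}+\frac1\epsilon(Z+\eta^p)^q .$$
Consider any minimum point of $V$ on $\mathcal G\cap\{X\le\frac14\}$. There $V\le V(0)<0$.

The function $X-X^{3/2}$ is increasing and at least $X/2$ on $[0,\frac14]$. Also $X\ge\eta$, $Z\ge0$, and $Y$ is bounded. Hence $V\le V(0)$ gives $Y\ge2\eta$, while $V<0$ and (16) give
$$X\le CY,\qquad (Z+\eta^p)^q\le C\epsilon Y,\qquad Y^p\le C(Z+\eta^p)\le C\epsilon.\tag{18}$$
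In particular $X<\frac14$, $t>-\tau$, and $y$ is close to $0$.

For fixed $\epsilon,\eta$ and large $j$, we have $Z+\eta^p>0$ on $\mathcal G_j$. Minimum points $P_j$ of $V$ on $\mathcal G_j\cap\{X\le\frac14\}$ subconverge to a minimum point $P_\infty$ on $\mathcal G$. The quantities in (18) are positive, so (18) holds at $P_j$ with larger constants. We show that $P_j$ can be neither interior nor on the boundary.

*Step 4: the interior case.* Let $\|\xi\|^2=\xi\cdot(I+A)^{-1}\xi$. Since $DY=\exp(x_1)Ae+Ye_1$,
$$\frac1\epsilon=DX\cdot e\le\|DX\|\,\|(I+A)e\|\le C\|DX\|\,(\|DY\|+1).$$
By (5), $|DX|_F^2+|DY|_F^2\ge c/\epsilon$.

We have $|LX|\le C/\epsilon$. Since $Y>0$ and $|FA|\le C$,
$$LY=YF^{11}+2\exp(x_1)F(e_1,Ae)+O(1)\ge-C.$$
By concavity of the $q$th power, (9) and (18),
$$L(Z+\eta^p)^q\le C(Z+\eta^p)^{-1/(4p)}\le CY^{-1/4}.$$
Combining these and using $X\le CY$,
$$\begin{aligned}\epsilon LV&\le C+CY^{-1/4}-\tfrac34\epsilon\big(X^{-1/2}|DX|_F^2+Y^{-1/2}|DY|_F^2\big)\\&\le C+CY^{-1/4}-cY^{-1/2}.\end{aligned}$$
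This is negative, because $Y\le C\epsilon^{1/p}$. So $P_j$ is not interior.

*Step 5: the boundary case.* We have $x_n\le\epsilon/4$, and $\nu=e_n$ on $\partial\Omega\cap\{x_n=0\}$. So for small $\epsilon$ we have $e\cdot\nu>0$, and also $\beta\cdot e_1\geq\frac12$. By (3) and (9),
$$\partial_\beta V\le\frac1\epsilon\big(\nu^*(y)\cdot e_n\big)_+-\frac Y2.\tag{19}$$
By continuity, it suffices to show that the right side is negative at $P_\infty$. We estimate the two terms of (17) there.

Fix $\theta<\frac12$ with $2\theta>q$. By (16) and (18),
$$|y'|^2\le CZ^{2\theta-q}\,\epsilon Y.$$
For small $\epsilon$, this term contributes at most $Y/8$ to (19). Now fix $\epsilon$.

The inequality $Y\ge2\eta$ gives $e\cdot y\ge2\eta(\exp(-x_1)-1)$, and hence
$$(e\cdot y)_-\le Y\,(x_1)_+ .$$
If $e\cdot y<0$, then $Y\le C\eta$. By (18) and (16), $x_n$, $y$ and $t$ tend to $0$ at such minimum points as $\eta\to0$. These points therefore accumulate only over $\mathcal K$, where $x_1\le0$. So for small $\eta$ the second term of (17) also contributes at most $Y/8$.

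Thus $\partial_\beta V<0$ at $P_j$, which contradicts minimality. ∎

## 5. The upper bound for the Hessian

For $k=1$, the bound $|A|\le C$ follows from $S\le C$. In this section assume $k\ge2$. For a matrix $X$ write $|X|_F^2=\operatorname{tr}(X^TFX)$.

**Lemma 5.** *For symmetric $X$,*
$$|X|_F^2\le C|A|\big(-S_{AA}[X,X]+S_A[X]^2\big).$$

*Proof.* Work in the basis $e_i$ of §2, and put $\mathcal Q(X)=-\partial_s^2\log\sigma_k(A+sX)|_{s=0}$. Since $S\asymp1$, it suffices to show that $\sum_{i,j} f_iX_{ij}^2\le C\lambda_1\mathcal Q(X)$. With $d$ the diagonal of $X$,
$$\mathcal Q(X)=\mathcal Q(d)+\sum_{i\ne j}\frac{\sigma_{k-2}(\lambda|ij)}{\sigma_k(\lambda)}X_{ij}^2.$$
The off-diagonal terms are controlled because $\sigma_{k-1}(\lambda|i)\le n\lambda_1\sigma_{k-2}(\lambda|ij)$.

For the diagonal terms, let $\Gamma_k$ be the Gårding cone. By hyperbolicity, $\sigma_k(\lambda+sd)=\sigma_k(\lambda)\prod_j(1+sr_j)$ with real $r_j$, so $\mathcal Q(d)=\sum r_j^2$. Suppose $\mathcal Q(d)<1$. Then $\lambda\pm d\in\Gamma_k$.

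Deleting an entry maps $\Gamma_l$ into $\Gamma_{l-1}$. Hence $\sum_{i\ge j}(\lambda_i\pm d_i)>0$ for $j\le k$. This gives $|\sum_{i\ge j}d_i|\le n\lambda_j$ for $j\le k$, and so $|d_j|\le2n\lambda_j$ for $j<k$.

Put $m=\lambda+d$ and $\sigma=\sum_{i\ge k}m_i\in(0,2n\lambda_k]$. Since $(m_{k-1},\dots,m_n)\in\Gamma_2$,
$$\sum_{i\ge k}m_i^2<\sigma^2+2m_{k-1}\sigma\le C\lambda_{k-1}\lambda_k.$$
Therefore $f_id_i^2\le C\lambda_1$ for all $i$. Homogeneity in $d$ finishes the proof. ∎

**Lemma 6.** *Let $\xi(x)$ be a smooth vector field and $P=A(\xi,\xi)$. For every $\delta>0$,*
$$LP\ge-\delta|Du_t|^2-C_\delta|A|\,\mathcal T,$$
*where $C_\delta$ also depends on $\|\xi\|_{C^2}$.*

*Proof.* We use the original variables. Fix a point, let $e$ be the value of $\xi$ there, and let dots denote derivatives along the line $x+se$ at $s=0$. Put $X=\dot A$, so that $\dot y=Ae$ and $\ddot y=Xe$. By (5), $|X|\le C|A|^{1/2}|X|_F$. The equation gives $|\dot S|\le C(|Du_t|+|A|)$.

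We remove the first derivative of $g$ by a change of frame, an algebraic version of the rotations in [HQWW1]. Let $N=\omega\,g^{-1}y\,(Ae)^T$ at the point, so that $\dot g=N^Tg+gN$. With $R=I-sN$, the value of $S$ along the line is unchanged if we replace $(g,A)$ by $(R^TgR,R^TAR)$.

The first derivative of $R^TgR$ vanishes, and its second derivative is $O(|A|^2+|X|)$. The first two derivatives of $R^TAR$ are
$$\hat X=X-N^TA-AN\qquad\text{and}\qquad \ddot A-2(N^TX+XN)+2N^TAN.$$
For bounded vectors $v$ we have $|Av|_F^2\le C|A|$. Hence
$$|\operatorname{tr}(FXN)|\le C|A|^{1/2}|X|_F,\qquad \operatorname{tr}(FN^TAN)\le C|A|^2,\qquad |X-\hat X|_F^2\le C|A|^3.$$

Put $J=-S_{AA}[\hat X,\hat X]\ge0$. Differentiate the equation twice. Since $\Phi_{ss}\le0$ and the derivative of $S$ with respect to $g$ is bounded,
$$Lu_{ee}\ge cJ-C\big(|A|^2+|A||Du_t|+|A|^{1/2}|X|_F\big).$$
The derivatives of $\xi$ contribute
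$$|LP-Lu_{ee}|\le C\big(\mathcal T^{1/2}|X|_F+|A|\mathcal T\big).$$
Since $S_A[\hat X]=\dot S$, Lemma 5 gives $|X|_F\le C|A|^{1/2}(J^{1/2}+|Du_t|+|A|)$. Thus
$$LP\ge cJ-C(|A|\mathcal T)^{1/2}\big(J^{1/2}+|Du_t|\big)-C|A|\mathcal T,$$
and Young's inequality completes the proof. ∎

**Proposition 7.** *$|A|\le C$ on $\overline\Omega\times[0,T)$.*

*Proof.* Fix $t_1<T$ and work on $\overline\Omega\times[0,t_1]$. Let $M$ be the maximum of $|A|$ there. All thresholds for $M$ below are independent of $t_1$.

*Step 1. For each $\delta\in(0,1)$, we have $\mu\le\delta M$ if $M$ is large.*

Let $K=C_1/\delta^2$ with $C_1$ large. By (10), we can choose $r$ so that $H\le1/K$ and $\rho$ is the distance function on $\{\rho\le r\}$. On this set consider
$$\Psi=H+KH^2-\delta M\rho.$$
For large $M$, we have $\Psi\le0$ on the parabolic boundary. At an interior maximum, $(1+2KH)DH=\delta M\,D\rho$, so $|DH|\ge\delta M/3$. Since $|LH|\le CM$, $L\rho\le C$ and $F\ge cM^{-1}I$,
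$$L\Psi\ge-CM+cK\delta^2M>0.$$
This is impossible, so $\Psi\le0$. Hence $\mu=\partial_\nu H\le\delta M$.

*Step 2. Let $\xi$ be a smooth vector field with $|\xi|\le1$, and let $P=A(\xi,\xi)$. Let $a\in(0,1]$ and $\Lambda\geq1$, and suppose $P\ge aM$ somewhere. If $M$ is large in terms of $a$, $\Lambda$ and $\|\xi\|_{C^2}$, then at some point of $\partial\Omega\times[0,t_1]$,*
$$P\ge aM/2,\qquad \partial_\beta P\le-\Lambda M.\tag{20}$$

Take a point with $P\ge aM$ as base point. It has $t_0\ge\tau$ if $M$ is large. Choose $\delta>0$ with $\delta u_t^2\le a/6$. By (3), $\partial_\beta(\rho+H)=\chi(1+\mu)$. By Proposition 4, the function
$$\phi=\tfrac a6\big(1-\exp(-\Lambda'(\rho+H))\big)\in[0,\tfrac a6]$$
satisfies $\partial_\beta\phi\ge(\Lambda+1)(1+\mu)$ for large $\Lambda'$. With $Q$ from Lemma 3, consider on $\{Z\le h\}$
$$\Psi=\frac PM+\delta u_t^2+\phi+BQ-\frac{2Z}h .$$
Since $L(u_t^2)\ge c|Du_t|^2/M$, Lemma 6 gives
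$$L(P/M+\delta u_t^2+\phi)\ge-C\mathcal T.$$
By (15) we can fix $B$, independently of $h$, so that $L\Psi\ge\mathcal T-CB-C/h$. Then fix $h<\min(\tau,1)$ so small that $BQ\le a/6$ and $B|\partial_\beta Q|\le1+\mu$ on $\{Z\le h\}$.

Now $\Psi\ge a$ at the base point and $\Psi<0$ on $\{Z=h\}$. At a maximum of $\Psi$ we thus have $Z<h$ and $\mathcal T\ge P\ge aM/2$. For large $M$ this makes $L\Psi>0$, so the maximum lies on $\partial\Omega$. There (9) gives
$$0\ge\partial_\beta\Psi\ge\partial_\beta P/M+\Lambda,$$
which proves (20).

*Step 3: conclusion.* Suppose $M$ is large. Step 2 with a constant $\xi$ and $a=1$ gives a boundary point where $|A|\ge M/2$.

At that point, $\beta$ and the tangent space are $A$-orthogonal and uniformly transversal, and $A(\beta,\beta)=\mu\chi$. By Step 1, some unit tangent vector $\xi_0$ therefore has $A(\xi_0,\xi_0)\ge aM$, with $a>0$ depending only on $\chi_0$.

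Apply Step 2 to $\xi=\xi_0-(\xi_0\cdot D\rho)D\rho$, which is tangent along all of $\partial\Omega$. By (4) and the concavity of $\rho^*$, we have $\partial_\beta P\ge-C_2M$ on the whole boundary. This contradicts (20) when $\Lambda>C_2$. ∎

## 6. The lower bound for the Hessian

By Propositions 4 and 7 and (P2), for every $k$, all derivatives of $u$ of positive order are bounded.

**Proposition 8.** *$A\ge cI$ on $\overline\Omega\times[0,T)$.*

*Proof.* For $k=n$ this follows from $\det A\ge c$. Let $k<n$, and let $\lambda$ be the least eigenvalue of $g^{-1}A$. We first show that, in the viscosity sense,
$$L\lambda\le C(\lambda+|D\lambda|).\tag{21}$$

The function $(\sigma_n/\sigma_{n-k})^{1/k}$ is concave on positive matrices. By (H2), $A\mapsto G(y,A^{-1})$ is therefore convex. Equivalently, for every symmetric $X$,
$$G_{AA}[X,X]+2\operatorname{tr}(FXA^{-1}X)\ge0.\tag{22}$$

Let a smooth $\varphi$ touch $\lambda$ from below at an interior point. Choose affine coordinates centred there such that, at the point, $g=I$, $A$ is diagonal and $A_{11}=\lambda$. Put $X=(u_{1ij})$, and let $\tilde X$ be $X$ with its first row and column replaced by zero.

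The function $u_{11}-\varphi g_{11}$ has a minimum at the point, so $|X-\tilde X|\le C(\lambda+|D\varphi|)$. Differentiating the equation twice, with $\partial_1y=\lambda e_1$, and applying (22) to $\tilde X$ gives
$$Lu_{11}=-G_{AA}[X,X]+O(\lambda)\le2E+C(\lambda+|D\varphi|),\qquad E=\operatorname{tr}(F\tilde XA^{-1}\tilde X).$$

Let $\zeta_i=-A^{-1}\tilde Xe_i$, so that $\zeta_1=0$ and $\zeta_i\perp e_1$. Let $\xi=e_1+\sum x_i\zeta_i$. The function $(A-\varphi g)(\xi,\xi)$ also has a minimum at the point. Applying $L$ to it,
$$\begin{aligned}0&\le Lu_{11}-L(\varphi g_{11})+\sum_if_i\big[4\,\partial_i(A-\varphi g)(e_1,\zeta_i)+2(A-\lambda I)(\zeta_i,\zeta_i)\big]\\&\le Lu_{11}-L\varphi-2E+\lambda\sum_if_i\big(C|\zeta_i|-2|\zeta_i|^2\big)+C(\lambda+|D\varphi|).\end{aligned}$$
This proves (21).

Suppose now that $\inf\lambda=0$. Time translates of $u$, minus constants, subconverge smoothly to a solution on $\overline\Omega\times[-\tau,0]$ with $A\ge0$ and $\lambda(x_0,0)=0$ for some $x_0$. The limit satisfies (3), (4), (21) and $\chi\ge\chi_0$. At each time it also satisfies $Du(\overline\Omega)=\overline{\Omega^*}$ and $\int_\Omega\det A=|\Omega^*|$.

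In particular $\lambda$ does not vanish identically on any time slice. By the strong maximum principle, $\lambda>0$ in $\Omega\times(-\tau,0]$. So $x_0\in\partial\Omega$, and Hopf's lemma gives $\lambda(x_0+s\beta,0)\ge cs$ for small $s>0$, where $\beta=\beta(x_0,0)$.

Since $G_x=0$, the nonnegative function $\beta\cdot(Du-Du(x_0,0))$ is annihilated by $L$. It is nonconstant on every time slice. Hopf's lemma gives $\mu(x_0,0)>0$.

A null vector $\xi$ of $A(x_0,0)$ is therefore tangential, because $\mu\,\nu\cdot\xi=A(\beta,\xi)=0$. By (4),
$$u_{\xi\xi\beta}=\mu D^2\rho(\xi,\xi)\le0.$$
Thus $\lambda(x_0+s\beta,0)\le Cs^2$, a contradiction. ∎

## 7. Proofs of the theorems

**Proof of Theorem A.** By (P1) there is a unique short-time solution with $\rho^*(Du)=0$ on $\partial\Omega$. While $D^2u>0$, the map $Du$ is an embedding that sends $\partial\Omega$ into, hence onto, the connected hypersurface $\partial\Omega^*$. So the solution is admissible.

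Restart at a small positive time, so that §§2–6 apply. Propositions 4, 7 and 8, with (P1) and (P2), show that the solution exists and is admissible for all time, with uniform bounds.

The function $v=u_t$ solves $Lv=0$, $\partial_\beta v=0$. This problem is uniformly parabolic and uniformly oblique, with uniformly smooth coefficients. We claim that for some $\vartheta<1$,
$$\operatorname{osc}v(\cdot,t+1)\le\vartheta\operatorname{osc}v(\cdot,t).$$
Otherwise, normalize $v$ to have range $[0,1]$ on suitable intervals $[t_j,t_j+1]$ and pass to a limit by Schauder estimates. The limit takes values in $[0,1]$ and attains both $0$ and $1$ at the final time. This contradicts the strong maximum principle and Hopf's lemma.

Since $\max v$ is nonincreasing and $\min v$ is nondecreasing, $v$ converges exponentially to a constant $a$. By Schauder estimates it does so in every $C^m$. Integrating in time gives $u-at\to u_\infty$, and $u_\infty$ is admissible by Proposition 8.

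For uniqueness, let $u^1+a_1t$ and $u^2+a_2t$ be admissible translating solutions with $a_1\ge a_2$. Then $u^1-u^2$ is a subsolution of a linear uniformly elliptic equation with no zeroth-order term. By convexity of $\Omega^*$, its derivative in the inward direction $\nu^*(Du^2)$ is nonnegative on $\partial\Omega$. By Hopf's lemma it is constant, and so $a_1=a_2$. ∎

**Proof of Theorem B.** By [CLW, Theorem 1.1], the Brenier solution of
$$\det D^2u_0=|\Omega^*|/|\Omega|,\qquad Du_0(\Omega)=\Omega^*$$
belongs to $C^{2,\alpha}(\overline\Omega)$. It then has $D^2u_0>0$ and satisfies an oblique boundary condition, so it is smooth by Schauder theory. Hence it is admissible. Apply Theorem A to it with $\Phi=k\log s-\log\psi(y)$ in (1), and set $b=\exp a$. ∎

**Proof of Theorem C.** Exhaust $\Omega,\Omega^*$ by smooth convex domains $\Omega_j,\Omega_j^*$. Let $(u_j,b_j)$ be given by Theorem B.

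*Bounds for $b_j$.* Choose a quadratic $q$ with $D^2q=\delta I$ and $Dq(\overline\Omega)\subset\Omega_1^*$. On $\partial\Omega_j$ we have $\partial_\beta(u_j-q)<0$. So $u_j-q$ has an interior minimum, where $D^2u_j\ge\delta I$. The same argument for the Legendre transform gives a point where $D^2u_j\le CI$. Hence $b_j\asymp1$.

The functions $u_j+t\log b_j$ solve the logarithmic flow for all $t\in\mathbb R$. Thus §3 applies at every time with $\tau=1$, and its constants are independent of $j$. In particular, (10) gives a uniform Hölder bound for $Du_j$ on $\overline{\Omega_j}$.

*Interior Hessian bound.* We may assume $k\ge2$. Let $B_{3R}(z)\subset\Omega_j$ with $R\le1$, and allow constants to depend on $R$. Take as base point a maximum point $x_0$ of $(R-|x-z|)^{2p}|A|$ in $B_R(z)$. Put
$$r=\tfrac12(R-|x_0-z|),\qquad M=|A(x_0)|=A(x_0)(\xi,\xi),$$
where $\xi$ is a constant unit vector. Then $|A|\le4^pM$ on $B_r(x_0)$. On $\{|x|\le r,\ Z\le h\}$ consider
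$$\Psi=\frac{A(\xi,\xi)}M+BQ-2\cdot4^{p}\Big(\frac{|x|^2}{r^2}+\frac Zh\Big).$$
Here $Du_t=0$. By Lemma 6 and (15), we may take $B=Cr^{-2}$ and then $h=cr^{2p}$ so that $BQ\le\frac12$ and $L\Psi\ge\mathcal T-C/h$.

The function $\Psi$ equals $1$ at the base point and is negative where $|x|=r$ or $Z=h$. At its maximum, therefore, $M/2\le\mathcal T\le Cr^{-2p}$. This bounds $|A|$ on $B_{R/2}(z)$ independently of $j$.

*Passage to the limit.* By the interior Evans–Krylov and Schauder estimates, a subsequence of the $u_j$, minus constants, converges in $C^\infty_{\rm loc}(\Omega)$ to a convex solution $u\in C^{1,\alpha}(\overline\Omega)$ of (2). The uniform Hölder bound gives $Du(\overline\Omega)=\overline{\Omega^*}$ and $Du(\partial\Omega)\subset\partial\Omega^*$. Hence $\Omega^*\subset Du(\Omega)$, and $\det D^2u\not\equiv0$ by Sard's theorem.

For $k<n$, inequality (21) is local and passes to the limit, so $D^2u>0$ in $\Omega$ by the strong maximum principle. For $k=n$ this follows from the equation. Thus $Du$ is an injective local diffeomorphism of $\Omega$ whose open image lies between $\Omega^*$ and $\overline{\Omega^*}$. That image is $\Omega^*$. ∎
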